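\documentclass[12pt]{amsart}
\usepackage{amscd, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{pr}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{tm}[equation]{Theorem}

\newcommand{\proj}{{\mathbf P}}
\newcommand{\oh}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Sb}{{\mathcal S}}
\newcommand{\Qb}{{\mathcal Q}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\gl}{{\mathfrak{gl}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Gonality and Symmetric Powers of Very General Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}

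\section{Introduction}

A good deal is known about the genus of curves on a very general surface
$X\subset\proj^3$ of degree $d\geq5$. Clemens \cite{Cl} showed that there
are no rational curves, and Ein \cite{E} extended this to complete
intersections. Xu \cite{X} found the least genus which occurs. Coskun and
Riedl \cite{CR} proved that on the quintic, the last open case, the genus
grows at least linearly with the degree.

The gonality, by which we mean the least degree of a map from the
normalization to $\proj^1$, is harder to control, since curves of fixed
gonality can have any genus. A tangent plane section has gonality at most
$d-2$. Lopez and Pirola \cite{LP} proved that no family of curves
\emph{covering} $X$ does better; see \cite{BCFS} for covering families in
higher dimension. For arbitrary curves, Bastianelli, De Poi, Ein, Lazarsfeld
and Ullery \cite[\S3]{BDELU} obtained the lower bound $d-3$. In particular,
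their bound leaves open whether a very general quintic contains a
hyperelliptic curve.

We show that it does not, and that the same is true for all complete
intersection surfaces of general type. More precisely, let $X$ be a very
general complete intersection surface with $K_X=\oh_X(r)$ and $r\geq1$. Our
first main result, Theorem \ref{rational}, is that $\Sym^{r+1}X$ contains no
rational curve. Thus every irreducible curve $C\subset X$ satisfies
$$\gon(C)\geq r+2 .$$
For surfaces in $\proj^3$ it follows that the least gonality is exactly
$d-2$, for every $d\geq5$.

Our second main result, Theorem \ref{hyperbolic}, concerns curves of any
genus in the symmetric powers. We prove that $\Sym^kX$ is algebraically
hyperbolic for all $k\leq r$. For a surface in $\proj^3$ of degree $d\geq8$
we get the exact range:
$$\Sym^kX\text{ is algebraically hyperbolic}\iff k\leq d-3 .$$
The case $k=1$, $d=5$ is the theorem of \cite{CR}, without their explicit
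constant. Cadorel, Campana and Rousseau \cite{CCR} prove the stronger
property of Kobayashi hyperbolicity for $\Sym^kX$, but need $d$ to exceed a
quadratic function of $k$. For $d=5,6,7$ we do not decide whether
$\Sym^{d-3}X$ is algebraically hyperbolic.

Section \ref{families} collects what we need about curves which deform with
$X$. The construction of canonical forms on such curves is that of Ein
\cite{E} and Voisin \cite{V}, and the use of families invariant under the
projective group is taken from \cite{V}.

In Section \ref{trace} we take the traces of these forms along a map $C\to B$
of degree $k$. This is the method of \cite{LP}, \cite{BCD} and \cite{BDELU},
where the vanishing of the traces for $B=\proj^1$ is used to restrict the
position of the points in a fiber. We keep the traces together as a single
tensor, which also records how the curve deforms. When $k=r+1$, its vanishing
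shows that the motion of $C$ at the points of a fiber depends only on the
restriction of the deformed equations to one line.

Section \ref{rat} shows that this cannot happen. The most delicate cases are
the quintic and the sextic. There we find that the points which $X$ cuts on
the line have constant cross-ratios, and we conclude by counting parameters.
A few curves of multitangent lines have to be treated separately.

In Section \ref{hyp} the curve $B$ is arbitrary. The tensor then defines a
map from $B$ to a projective space, of degree at most $2g(B)-2$. We show that
a point of the fiber can be recovered from the tensor up to finite ambiguity,
and this bounds the degree of $C$.

\section{Families of Curves}
\label{families}

\subsection{Complete Intersections}

We work over $\C$. Fix integers $2\leq d_1\leq\dots\leq d_n$ with
$$r=\sum_{j=1}^n(d_j-1)-3\geq1 ,$$
and put $m=r-1$. Let $V$ be a vector space of dimension $n+3$, let $\proj$ be
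the space of lines in $V$, and let $S^a=\Sym^aV^*$. We use the same letter
for a point of $\proj$ and for a vector representing it.

Throughout, $F=(F_1,\dots,F_n)$ is a very general element of
$\bigoplus S^{d_j}$ and $X\subset\proj$ is its zero locus, so that
$K_X=\oh_X(r)$. Let $I_X$ be the homogeneous ideal of $X$. The smooth
complete intersections of this type form a smooth open subset $\HH$ of the
Hilbert scheme, with tangent space $\bigoplus S^{d_j}/I_X(d_j)$ at $[X]$. We
write $\XX\subset\proj\times\HH$ for the universal surface.

\subsection{Curves in Symmetric Powers}
\label{dictionary}

We use the familiar correspondence between pencils on curves in a surface and
rational curves in its symmetric powers (see \cite[\S2.3]{G} for the
hyperelliptic case). By a \emph{$k$-sheeted curve over $B$} we mean a diagram
$$
\begin{CD}
C @>{f}>> X\\
@V{\pi}VV\\
B
\end{CD}
$$
in which $B$ and $C$ are smooth irreducible projective curves, $\pi$ has
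degree $k$, and $f$ is nonconstant and injective on a general fiber of $\pi$.
We put $\deg f=\deg f^*\oh(1)$. A curve of gonality $k$ in $X$ gives a
$k$-sheeted curve over $\proj^1$.

Such a diagram defines a nonconstant map $B\to\Sym^kX$. Conversely, a
nonconstant map $B\to\Sym^kX$ defines an effective cycle on $B\times X$. At
least one of its components is not of the form $B\times\{x\}$, and the
normalization of each such component is a $k'$-sheeted curve over $B$ with
$k'\leq k$. The sum of the numbers $\deg f$ over these components, counted
with multiplicity, is the degree of $B$ for a fixed ample class on $\Sym^kX$.

\subsection{Canonical Forms}

Since $X$ is very general, every curve on it deforms with it. We can also
make the deformation compatible with the action of $\PGL(V)$.

\begin{lm}
\label{spread}
Let $C$ be a smooth irreducible projective curve with nonconstant maps
$f:C\to X$ and $\rho:C\to\proj^1$. There are an analytic neighborhood $U$ of
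$[X]$ in $\HH$, a smooth proper family $\CC\to U$ with central fiber $C$, and
extensions $f:\CC\to\XX|_U$ over $U$ and $\rho:\CC\to\proj^1$, with the
following property. The vector field on $\XX$ induced by any element of
$\gl(V)$ lifts to a vector field on $\CC$ which annihilates $\rho$.
\end{lm}

\begin{proof}
The quadruples $(X,C,f,\rho)$ are parametrized by countably many smooth
irreducible varieties mapping to $\HH$. We may assume that $[X]$ is not in
the image of any of these maps which is not dominant, and that it is a
regular value of the others. A local section then gives a family over a
neighborhood of $[X]$.

Since $X$ is of general type and spans $\proj$, its stabilizer in $\PGL(V)$
is finite. Let $U_0$ be a small slice transverse to the orbit, and $G_0$ a
small neighborhood of the identity. Then $G_0\times U_0$ maps isomorphically
onto a neighborhood $U$ of $[X]$. Restrict the family to $U_0$ and translate
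it by $G_0$.
\end{proof}

Let $M$ be the kernel of the evaluation map
$\bigoplus S^{d_j}\otimes\oh_\proj\to\bigoplus\oh_\proj(d_j)$. Its fiber
$M_z$ consists of the tuples $G=(G_1,\dots,G_n)$ vanishing at $z$. If
$z\in X$, such a tuple gives a tangent vector $(0,G)$ to $\XX$ at $(z,[X])$,
which moves the surface and keeps the point fixed.

\begin{pr}
\label{forms}
In the situation of Lemma \ref{spread} there is a homomorphism
$\varphi:f^*M(r)\to K_C$ with the following properties. Let $q\in C$ be a
point at which $f$ is an immersion, let $z=f(q)$, and regard $\varphi_q$ as a
functional on $M_z$, defined up to a scalar.

(i) $\varphi_q(G)=0$ if and only if $(0,G)$ lies in the image of $T_q\CC$.

(ii) $\varphi_q\neq0$.

(iii) $\varphi_q(G)=0$ if every $G_j$ lies in $I_X$.

(iv) $\varphi_q(l\,\partial_vF)=0$ for every $v\in V$ and every linear form
$l$ vanishing at $z$.

The same holds on every fiber of $\CC\to U$.
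\end{pr}

\begin{proof}
Both $\CC$ and $\XX$ are smooth over $U$. So the cokernel of
$T\CC|_C\to f^*T\XX$ equals the cokernel $N$ of $TC\to f^*TX$. The wedge
product gives a map $N\to K_C\otimes f^*K_X^{-1}$, which is an isomorphism
where $f$ is an immersion. Composing $f^*M\to f^*T\XX\to N$ with this map and
twisting by $\oh(r)$ defines $\varphi$. Properties (i) and (iii) are clear.

The image of $T_q\CC$ is a hyperplane in the tangent space of $\XX$, and it
contains all the vectors induced by $\gl(V)$. It therefore surjects onto
$T_z\proj$. So it cannot contain the kernel of the projection to $T_z\proj$,
which consists of the vectors $(0,G)$. This proves (ii). Finally, the
endomorphism $w\mapsto l(w)v$ induces the vector $(0,-l\,\partial_vF)$, which
gives (iv).
\end{proof}

\subsection{Dependent Sets of Points}

Call a finite set $\Gamma\subset\proj$ \emph{$m$-dependent} if the vectors
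$z^m\in\Sym^mV$, for $z\in\Gamma$, are linearly dependent. Equivalently,
$\Gamma$ fails to impose independent conditions on forms of degree $m$. We
will use the classification of the smallest such sets. Part (i) is classical,
and both parts can be found in \cite{Co}.

\begin{tm}
\label{points}
Let $m\geq1$ and let $\Gamma$ be a minimal $m$-dependent set.

(i) If $|\Gamma|\leq2m+1$, then $\Gamma$ consists of $m+2$ collinear points.

(ii) If $m\geq3$ and $2m+2\leq|\Gamma|\leq3m$, then either $\Gamma$ consists
of $2m+2$ points on a plane conic, or it consists of $3m$ coplanar points
forming the intersection of a cubic and a curve of degree $m$ with no common
component.
\end{tm}

In particular, an $m$-dependent set has at least $m+2$ points. If it has
exactly $m+2$, they are collinear, the linear relation among the $z^m$ is
unique up to a scalar, and all its coefficients are nonzero. These last
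statements are also true for $m=0$.

\section{The Trace}
\label{trace}

\subsection{The Trace Tensor}

Fix a $k$-sheeted curve over $B$, and choose a family as in Lemma
\ref{spread}. If $B=\proj^1$ we take $\rho=\pi$; otherwise any $\rho$ will
do. Call $b\in B$ \emph{good} if $\pi$ is \'etale over $b$, and $f$ is
injective on $\pi^{-1}(b)$ and an immersion at each of its points. We then
identify the fiber with its image $Z=Z_b\subset X$, and write $\varphi_z$ in
place of $\varphi_q$. A local coordinate at $b$ and a choice of vectors
representing the points of $Z$ fix the scale of each $\varphi_z$.

Put $E=\bigoplus S^{d_j-1}$. For $P\in E$ and $\alpha,\beta\in V^*$, the
formula $z\mapsto(\alpha(z)\beta-\beta(z)\alpha)P$ defines a section of
$M(1)$. We define $u_z\in\Hom(E,\Lambda^2V)$ by
\begin{equation}
\label{udef}
\langle u_z(P),\alpha\wedge\beta\rangle
=\varphi_z\bigl((\alpha(z)\beta-\beta(z)\alpha)P\bigr).
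\end{equation}
The right side is zero when $\alpha$ and $\beta$ both vanish at $z$, so $u_z$
takes its values in $z\wedge V$. The products $\beta P$ with $\beta(z)=0$
span $M_z$, so $u_z\neq0$.

Multiplying these sections by forms of degree $m=r-1$ and applying $\varphi$
gives holomorphic $1$-forms on $C$. Their traces are holomorphic $1$-forms on
$B$. Together the traces make up an element
$$\lambda\in\TT\otimes H^0(B,K_B),\qquad
\TT=\Sym^mV\otimes\Hom(E,\Lambda^2V),$$
whose value at a good point is
\begin{equation}
\label{lambda}
\lambda(b)=\sum_{z\in Z}z^m\otimes u_z .
\end{equation}

If $B=\proj^1$ then $\lambda=0$. So $Z$ is $m$-dependent, and
$k\geq m+2=r+1$. This is the bound which comes from the arguments of \cite{E}
and \cite{BDELU}.

\begin{cor}
\label{easy}
For $k\leq r$, every map $\proj^1\to\Sym^kX$ is constant. In particular, $X$
contains no rational curve.
\end{cor}

\subsection{Pencils of Degree $r+1$}

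In the borderline case, equation \eqref{lambda} says much more. Given a line
$\ell$ and a point $z\in\ell$, let $l_z$ denote a nonzero linear form on
$\ell$ vanishing at $z$.

\begin{pr}
\label{line}
Suppose that $B=\proj^1$ and $k=r+1$, and let $b$ be good. Then $Z$ lies on a
line $\ell$. There are functionals $\psi_j$ on the forms of degree $d_j-1$ on
$\ell$, not all zero, such that for each $z\in Z$ the functional $\varphi_z$
is a nonzero multiple of
\begin{equation}
\label{phipsi}
G\longmapsto\sum_j\psi_j\bigl(G_j|_\ell/l_z\bigr).
\end{equation}
They satisfy
\begin{align}
\sum_j\psi_j(\partial_vF_j|_\ell)&=0&&\text{for all }v\in V,
\label{partials}\\
\psi_j(H|_\ell/l_z)&=0&&\text{for all }j,\ z\in Z,\ H\in I_X(d_j).
\label{ideal}
\end{align}
The same holds on every fiber of $\CC\to U$.
\end{pr}

\begin{proof}
The set $Z$ consists of $m+2$ points and is $m$-dependent, so it lies on a
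line $\ell$. Since the relation among the $z^m$ is unique, the vanishing of
\eqref{lambda} makes the $u_z$ proportional. For distinct $z,z'\in Z$, the
spaces $z\wedge V$ and $z'\wedge V$ meet in $\C\,z\wedge z'$. So there is a
nonzero functional $\psi=(\psi_j)$ on $E$ such that every $u_z$ is a nonzero
multiple of $P\mapsto\psi(P)\,z\wedge z'$. By \eqref{udef}, there is a
constant $\kappa\neq0$, depending on $z$ and $z'$, with
$$\varphi_z(\beta P)=\kappa\,\beta(z')\,\psi(P)
\qquad\text{whenever }\beta(z)=0 .$$
Taking $\beta$ to vanish on $\ell$, we see that $\varphi_z$ kills every tuple
which vanishes on $\ell$. Taking $\beta(z')\neq0$, we see that $\psi$ does
too, and we obtain \eqref{phipsi}. Equations \eqref{partials} and
\eqref{ideal} now follow from parts (iv) and (iii) of Proposition
\ref{forms}. Nothing in the argument is special to the central fiber.
\end{proof}

We will exploit these equations by means of a simple fact about binary forms.

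\begin{lm}
\label{binary}
Let $H=l_1^{e_1}\cdots l_s^{e_s}$ be a binary form of degree $d$, with the
$l_i$ pairwise nonproportional and all $e_i\geq1$. Let $\psi$ be a functional
on forms of degree $d-1$ which kills both partial derivatives of $H$, and put
$\gamma_i=\psi(H/l_i)$. Then $\sum e_i\gamma_il_i=0$. If at most two of the
$\gamma_i$ are nonzero, then $\psi$ kills every multiple of
$H/(l_1\cdots l_s)$.
\end{lm}

\begin{proof}
The first claim follows from $\partial_vH=\sum e_il_i(v)H/l_i$. Any two of
the $l_i$ are independent, so under the last hypothesis all the $\gamma_i$
vanish. It remains to note that the products $l_1\cdots l_s/l_i$ span the
forms of degree $s-1$.
\end{proof}

\section{Rational Curves}
\label{rat}

Our goal in this section is to show that there is no $(r+1)$-sheeted curve
over $\proj^1$. Suppose that there is one, and let $\ell_b$ be the line given
by Proposition \ref{line}. Three remarks will be used repeatedly.

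First, $\ell_b$ moves with $b$, because $f$ is nonconstant and $X$ contains
no line. Second, for general $b$ all the points of $Z_b$ have the same
multiplicity in $\ell_b\cap X$, because $C$ is irreducible. Third, any part
of the cycle $\ell_b\cap X$ which has degree at most $r$ and depends
rationally on $b$ is constant, by Corollary \ref{easy}.

\subsection{Multitangent Lines}

There are three situations in which Proposition \ref{line} leads to no
contradiction by itself. In each of them the lines belong to an explicit
curve, whose canonical class we can compute.

\begin{lm}
\label{multi}
There is no nonconstant family of lines $\ell_b$, parametrized by $\proj^1$,
whose general member is of one of the following kinds.

(i) $X$ is a sextic in $\proj^3$, and $F|_\ell$ is a square.

(ii) $X$ has type $(2,4)$, the line lies on the quadric, and $F_2|_\ell$ is a
square.

(iii) $X$ is a quintic in $\proj^3$, and $\ell\cap X=2x+2y+p$, where $p$ is
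independent of $b$, and $x\neq y$ have the same tangent plane.
\end{lm}

\begin{proof}
Let $\Sb$ and $\Qb$ be the tautological subbundle and quotient bundle on the
Grassmannian $\Gr$ of lines, and let $L=c_1(\Sb^*)$. Then
$c_1(\Sym^a\Sb^*)=\binom{a+1}{2}L$. If $W$ is a bundle of rank $w$, the
bundle $\proj(W)$ of lines in $W$ has relative canonical class
$-w\xi-c_1(W)$, where $\xi=c_1(\oh(1))$.

In each case we lift the family to a curve $D$ which is the zero locus of a
general member of a generating space of sections of a vector bundle. Such a
curve is smooth. We show that $K_D$ has positive degree on the family. This
is impossible for a nonconstant map $\proj^1\to D$.

(i) On $\proj(\Sym^3\Sb^*)$, squaring embeds $\oh(-2)$ in $\Sym^6\Sb^*$. Let
$D$ be the zero locus of the section defined by $F$ in the quotient, which
has rank $6$. Adjunction gives
$$K_D=-4L-(4\xi+6L)+(21L+2\xi)=11L-2\xi .$$
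Since $X$ contains no line, $F$ trivializes $\oh(-2)$ on $D$. So $K_D$ is
numerically equal to $11L$.

(ii) The lines on the quadric form a smooth threefold with canonical class
$-2L$. We make the same construction on $\proj(\Sym^2\Sb^*)$ over it. This
gives
$$K_D=-2L-(3\xi+3L)+(10L+2\xi)=5L-\xi ,$$
and again $\xi$ is numerically trivial on $D$.

(iii) The sevenfold $\proj(\Qb^*)\times_{\Gr}\proj(\Sym^2\Sb^*)$ parametrizes
a line $\ell$, a plane $\Pi\supset\ell$, and a length two subscheme
$\zeta\subset\ell$ with equation $R$. Let $\eta$ and $\xi$ be the classes of
$\oh(1)$ on the two factors. The canonical class is $-6L-2\eta-3\xi$. Let
$\WW$ be the bundle of rank $6$ with fiber $H^0(\oh_\Pi(5)/I_\zeta^2)$. There
is an exact sequence
$$0\to{\mathcal L}\otimes\frac{\Sym^4\Sb^*}{R\cdot\Sym^2\Sb^*}\to\WW\to
\frac{\Sym^5\Sb^*}{R^2\cdot\Sb^*}\to0 ,$$
where $\mathcal L$ is the line bundle of linear forms on $\Pi$ vanishing on
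$\ell$, of class $\eta-L$. The sequence shows that quintics generate $\WW$,
and that
$$c_1(\WW)=2(\eta-L)+(7L+3\xi)+(14L+4\xi).$$
Let $D$ be the zero locus of the section of $\WW$ defined by $F$. Then
$K_D=13L+4\xi$.

Our family lifts to $D$, with $\zeta=\{x,y\}$ and $\Pi$ the common tangent
plane. Along the family we have $F|_\ell=R^2l_p$, and this is never zero. As
$p$ is fixed, the linear forms on $\ell$ vanishing at $p$ make up a line
bundle of class $L$. Hence $L-2\xi$ has degree zero on the family, and $K_D$
has the same degree as $15L$.
\end{proof}

\subsection{Surfaces in $\proj^3$}

Here $n=1$, and we write $d=d_1$, so that $r=d-4$. It takes six conditions
for a plane section to have a triple point at a given point, while the
pointed planes form a family of dimension five. So no plane section of $X$
has a triple point, and only finitely many lines meet $X$ with multiplicity
at least $3$ at any given point. It follows that
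\begin{equation}
\label{three}
\text{a cycle of degree $3$ lies in $\ell\cap X$ for only finitely many
lines $\ell$.}
\end{equation}

The main step is to exclude transverse lines. It is here that we need the
whole family $\CC\to U$, and not just its first order part.

\begin{pr}
\label{transverse}
There is no $(d-3)$-sheeted curve over $\proj^1$ for which the general line
$\ell_b$ meets $X$ in $d$ distinct points.
\end{pr}

\begin{proof}
Suppose there is one. Let $\Omega$ be a small connected neighborhood of
$(b,[X])$ in $\proj^1\times U$, with $b$ general. Proposition \ref{line}
applies at every point of $\Omega$, and the line $\ell$ meets the
corresponding surface in the $d-3$ points of $Z$ and three further distinct
points $w_1,w_2,w_3$. We continue to write $F$ for an equation of that
surface.

By \eqref{ideal}, $\psi$ kills $F|_\ell/l_z$ for all $z\in Z$. Put
$\gamma_i=\psi(F|_\ell/l_{w_i})$. The $d$ quotients of $F|_\ell$ by its
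linear factors are a basis for the forms of degree $d-1$, so the $\gamma_i$
are not all zero. By \eqref{partials} and Lemma \ref{binary},
\begin{equation}
\label{gamma}
\gamma_1l_{w_1}+\gamma_2l_{w_2}+\gamma_3l_{w_3}=0 .
\end{equation}
Thus $\psi$ is determined up to a scalar by $F|_\ell$ and the subset $Z$ of
its roots.

We claim that for each $z\in Z$ the cross-ratio of $z,w_1,w_2,w_3$ is
constant on $\Omega$. Take a tangent vector to $\Omega$, and lift it to $\CC$
at the point lying over $z$. The vector fields of Lemma \ref{spread} do not
change the cross-ratio, and $\PGL(V)$ is transitive on pointed lines. So
after subtracting one of these fields, we may assume that $z$ and $\ell$ are
stationary to first order. The vector then maps to a tangent vector $(0,G)$
of $\XX$, and $\varphi_z(G)=0$ by Proposition \ref{forms}(i).

Choose coordinates $s,t$ on $\ell$ with $l_z=s$, and write the other factors
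of $F|_\ell$ as $t-t_is$ for $1\leq i\leq d-1$, with $t_1,t_2,t_3$
corresponding to $w_1,w_2,w_3$. If $\dot t_i$ is the derivative of $t_i$
along our vector, then for some constant $a$,
$$\frac{G|_\ell}{s}=a\,\frac{F|_\ell}{s}
-\sum_{i=1}^{d-1}\dot t_i\,\frac{F|_\ell}{t-t_is}.$$
Applying $\psi$ and using \eqref{phipsi}, we get
$\gamma_1\dot t_1+\gamma_2\dot t_2+\gamma_3\dot t_3=0$. On the other hand,
\eqref{gamma} says that $\sum\gamma_i=\sum\gamma_it_i=0$. So
$(\dot t_1,\dot t_2,\dot t_3)$ is a linear combination of $(1,1,1)$ and
$(t_1,t_2,t_3)$. The three points therefore move by an infinitesimal affine
transformation, which fixes $z$. This proves the claim.

It follows that the $d$ roots of $F|_\ell$ stay in a single projective
equivalence class on $\Omega$. Now fix a line $\ell=\{x_2=x_3=0\}$, and write
a form of degree $d$ as
$$A_0(x_0,x_1)+x_2A_2(x_0,x_1)+x_3A_3(x_0,x_1)\pmod{(x_2,x_3)^2}.$$
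Requiring the roots of $A_0$ to lie in the given class imposes $d-3$
conditions. Given $A_0$, there are finitely many choices for $\psi$ up to a
scalar, and \eqref{partials} imposes the two further conditions
$\psi(A_2)=\psi(A_3)=0$. So the image of $\Omega$ in $\Gr\times\HH$ lies in a
constructible set of dimension
$$\dim\HH+4-(d-1)\leq\dim\HH .$$
But $\ell_b$ moves with $b$, so this image has dimension $\dim\HH+1$.
\end{proof}

\begin{pr}
\label{hypersurface}
For $d\geq5$ there is no $(d-3)$-sheeted curve over $\proj^1$.
\end{pr}

\begin{proof}
If $d\geq7$, the cycle $\ell_b\cap X-Z_b$ has degree $3\leq r$, so it is
constant. By \eqref{three}, $\ell_b$ cannot move.

Let $d$ be $5$ or $6$, and consider the multiplicities of the roots of
$F|_\ell$ for general $b$. At least $d-3$ of them are equal. By Proposition
\ref{transverse} they are not all $1$. This leaves four possibilities.

Suppose that they are $(2,1,\dots,1)$, with double root $w$. Only two roots
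lie outside $Z$. By \eqref{partials}, \eqref{ideal} and Lemma \ref{binary},
$\psi$ kills the multiples of $l_w$, so it is a multiple of evaluation at
$w$. Then \eqref{partials} says that $X$ is singular at $w$.

Suppose that they are $(3,1,\dots,1)$. The triple root depends rationally on
$b$, so it is constant. This contradicts \eqref{three}.

The case $(2,2,2)$ is excluded by Lemma \ref{multi}(i).

Finally, suppose that $\ell\cap X=2x+2y+p$. Then $Z=\{x,y\}$, and $p$ is
constant. By Lemma \ref{binary}, $\psi$ kills the multiples of $l_xl_y$, so
it is a linear combination of the evaluations at $x$ and $y$. Now
\eqref{partials} says that $dF_x$ and $dF_y$ are proportional. This is
excluded by Lemma \ref{multi}(iii).
\end{proof}

\subsection{Higher Codimension}

\begin{pr}
\label{codim}
If $n\geq2$, there is no $(r+1)$-sheeted curve over $\proj^1$.
\end{pr}

\begin{proof}
Let $\ell=\ell_b$ for general $b$, and let $Y$ be the threefold defined by
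$F_1,\dots,F_{n-1}$. If $F_i$ does not vanish on $\ell$, then $d_i\geq r+1$.
This inequality can be rewritten as
\begin{equation}
\label{few}
\sum_{j\neq i}(d_j-1)\leq3 ,
\end{equation}
with equality exactly when $d_i=r+1$.

Assume first that $\ell\not\subset Y$, and choose such an $i$ with $i<n$.
Suppose that equality holds in \eqref{few}. Then $F_i|_\ell$ is the product
of the $l_z$ for $z\in Z$, and its quotients by the $l_z$ span the forms of
degree $d_i-1$. Applying \eqref{ideal} to the multiples of $F_i$ gives
$\psi_j=0$ whenever $d_j\geq d_i$. So some $d_j$ is less than $d_i$. Since
$d_i\leq d_n$, \eqref{few} then forces the type to be $(2,3,3)$. The
functional $\psi_1$ is evaluation at a vector $w$, and \eqref{partials} says
that the quadric $F_1$ is singular at $w$, which it is not.

If the inequality is strict, then $d_i\leq d_n\leq3$, and $r\geq1$ forces the
type to be $(3,3)$. Write $Z=\{x,y\}$ and $F_1|_\ell=l_xl_yl_w$. By
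\eqref{ideal}, both $\psi_1$ and $\psi_2$ kill $l_xl_w$ and $l_yl_w$, so they
are multiples of evaluation at $w$. The same reasoning shows that
$F_2|_\ell$ is proportional to $F_1|_\ell$, so $w\in X$. Then
\eqref{partials} says that $X$ is singular at $w$.

Now assume that $\ell\subset Y$. Then \eqref{few} holds with $i=n$, and $Y$
is a general threefold of type $(2)$, $(2,2)$, $(3)$, $(2,2,2)$, $(2,3)$ or
$(4)$. In the last five cases the variety of lines on $Y$ contains no
rational curve. For $(2,2)$ it is an abelian surface \cite{R}. For $(3)$ it
is a surface whose Albanese map is an immersion \cite{CG}. In the other three
cases it is a smooth curve, with canonical class $2L$, $3L$ or $5L$ by
adjunction.

We are left with type $(2,d)$, where $d\geq4$ and $r=d-3$. A smooth quadric
threefold contains no plane. So a cycle of degree $2$ lies in $\ell\cap X$
for only finitely many lines $\ell\subset Y$. If $d\geq5$, the cycle
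$\ell_b\cap X-Z_b$ has degree $2\leq r$. It is then constant, and $\ell_b$
cannot move.

If $d=4$, the multiplicities of $F_2|_\ell$ are $(2,2)$, $(2,1,1)$ or
$(1,1,1,1)$. The first case is excluded by Lemma \ref{multi}(ii). In the
second the double root is constant, and again $\ell_b$ cannot move. In the
third, we apply \eqref{partials} to vectors $v$ on $\ell$, for which
$\partial_vF_1|_\ell=0$. Together with \eqref{ideal} and Lemma \ref{binary},
this gives $\psi_2=0$. Then $\psi_1$ is evaluation at a singular point of
$Y$, which is absurd.
\end{proof}

We can now state our first main result.

\begin{tm}
\label{rational}
Let $X$ be a very general complete intersection surface with $K_X=\oh_X(r)$
and $r\geq1$. Then $\Sym^{r+1}X$ contains no rational curve, and every
irreducible curve in $X$ has gonality at least $r+2$. In particular, $X$
contains no hyperelliptic curve. If $X$ is a surface of degree $d\geq5$ in
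$\proj^3$, the least gonality of a curve in $X$ is $d-2$.
\end{tm}

\begin{proof}
By Section \ref{dictionary}, we have to exclude $k$-sheeted curves over
$\proj^1$ with $k\leq r+1$. This is done by Corollary \ref{easy} and
Propositions \ref{hypersurface} and \ref{codim}. For the last statement,
project a tangent plane section from the point of tangency.
\end{proof}

The bound is also attained for type $(2,d)$. The lines on the quadric through
a point of $X$ are parametrized by a conic, and each meets $X$ in $d-1=r+2$
further points.

\section{Algebraic Hyperbolicity}
\label{hyp}

Following Demailly \cite{D}, a projective variety with a fixed ample class is
\emph{algebraically hyperbolic} if there is a constant $c>0$ such that every
nonconstant map to it from a smooth irreducible projective curve $B$ has
degree at most $c\,(2g(B)-2)$.

\subsection{Comparison of Degrees}

We need two standard facts about constructible sets.

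\begin{lm}
\label{compare}
Let $W_1$ and $W_2$ be projective varieties with ample line bundles $H_1$ and
$H_2$, and let $\Theta\subset W_1\times W_2$ be constructible.

(i) There is a constructible subset of $\Theta$ which has the same image in
$W_1$ and has finite fibers over $W_1$.

(ii) Suppose that $\Theta$ has finite fibers over $W_1$. Then there is a
constant $c$ such that $\deg_CH_2\leq c\deg_CH_1$ for every map from a smooth
irreducible projective curve $C$ to $W_1\times W_2$ which takes the general
point into $\Theta$.
\end{lm}

\begin{proof}
In both parts we may assume that $\Theta$ is irreducible and locally closed.
For (i), a suitable linear section of $\Theta$ is dominant and generically
finite over the image. This settles the claim over a dense open subset of the
image, and we finish by induction on the dimension of the image.

For (ii), $H_1$ is big on the closure of $\Theta$. So some $aH_1-a'H_2$ with
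$a,a'>0$ has a nonzero section there. This gives the inequality for curves
not mapping into the zero locus of the section. The other curves are handled
by induction on $\dim\Theta$.
\end{proof}

\subsection{Decompositions of a Tensor}

Fix $k\leq r+1$. If $k=r+1$, assume that $r\geq4$. A \emph{decomposition} of
a nonzero tensor $\tau\in\TT$ is an expression
$$\tau=\sum_{z\in Z}z^m\otimes u_z ,$$
where $Z\subset X$ is a set of $k$ points and each $u_z$ is a nonzero element
of $\Hom(E,z\wedge V)$. If $k=r+1$, we also require that no $r$ points of $Z$
be collinear. We call $Z$ the \emph{support}.

\begin{pr}
\label{disjoint}
There is an integer $N$ such that no nonzero $\tau\in\TT$ has more than $N$
decompositions with pairwise disjoint supports.
\end{pr}

\begin{proof}
To a decomposition we attach the following curves: the lines through two
points of $Z$, the smooth conics through five points of $Z$, and, whenever
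some $u_z$ has one-dimensional image $\C\,z\wedge v$, the line through $z$
and $v$. Let $\Sigma$ be the set of points of $X$ on these curves. By
Corollary \ref{easy} none of the curves lies in $X$, so $|\Sigma|$ is at most
some constant $\sigma$.

Among $N'$ decompositions with disjoint supports, there are at most
$N'\sigma$ pairs in which the set $\Sigma$ of one member meets the support of
the other. So if $N'>2\sigma+1$, there are two decompositions with
\begin{equation}
\label{avoid}
Z\cap Z'=Z\cap\Sigma'=Z'\cap\Sigma=\emptyset .
\end{equation}
We show that this is impossible. Put $\Gamma=Z\cup Z'$. By \eqref{avoid}, a
line containing three points of $\Gamma$, or a smooth conic containing nine,
meets only one of $Z$ and $Z'$.

Let $z\in Z$ and $z'\in Z'$. If $u_z$ and $u_{z'}$ were proportional, their
image would be $\C\,z\wedge z'$, and $z'$ would lie in $\Sigma$. So they are
independent. Subtract the two decompositions and apply functionals on
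$\Hom(E,\Lambda^2V)$. We obtain two independent linear relations among the
$m$th powers of the points of $\Gamma$. In particular, $\Gamma$ remains
$m$-dependent after any one point is removed.

Suppose that $k\leq r=m+1$. Then $\Gamma$ has an $m$-dependent subset of at
most $2m+1$ points. For $m=0$ this is absurd. For $m\geq1$, Theorem
\ref{points}(i) gives $m+2\geq3$ collinear points. Since $m+2>k$, their line
meets both $Z$ and $Z'$, a contradiction.

Suppose that $k=m+2$, so that $m\geq3$ and $|\Gamma|-1=2m+3\leq3m$. No line
contains $m+1=r$ points of $\Gamma$, since they would all belong to one
support. So a conic through $2m+2$ points of $\Gamma$ is smooth. It meets
both supports, and therefore contains at most eight points of $\Gamma$. For
$m\geq4$ we have $2m+2>8$ and $2m+3<3m$, and Theorem \ref{points} gives a
contradiction.

It remains to treat $m=3$ and $|\Gamma|=10$. By Theorem \ref{points}, any
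nine points of $\Gamma$ either contain eight on a smooth conic, or form a
complete intersection of two plane cubics. Suppose that eight points lie on a
smooth conic, and remove one of them. Seven of the remaining nine points lie
on the conic, so the nine are not such a complete intersection. Hence eight
of them lie on a conic. This shares at least six points with the first conic
and so coincides with it. It then contains nine points of $\Gamma$, which we
have excluded.

So any nine points of $\Gamma$ are a complete intersection of two plane
cubics, and $\Gamma$ lies in a plane. Because of the two relations, a pencil
of plane cubics passes through all ten points. But the cubics through nine of
them form a pencil with no other base point.
\end{proof}

\begin{cor}
\label{recover}
There is a constructible set $\Theta\subset\proj(\TT)\times X$, with finite
fibers over $\proj(\TT)$, such that the support of every decomposition of
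every $\tau$ meets the fiber of $\Theta$ over $[\tau]$.
\end{cor}

\begin{proof}
For $1\leq j\leq N$, consider the tuples $([\tau],Z_1,\dots,Z_j)$ in which
the $Z_i$ form a maximal family of pairwise disjoint supports of
decompositions of $\tau$. By Chevalley's theorem they form a constructible
subset of $\proj(\TT)\times X^{kj}$. Replace it by a subset as in Lemma
\ref{compare}(i). Let $\Theta$ consist of the pairs $([\tau],x)$ such that
$x$ belongs to some $Z_i$ in one of the remaining tuples, for some $j$. By
Proposition \ref{disjoint}, every $\tau$ which has a decomposition occurs in
one of these tuples. By maximality, every support meets one of the $Z_i$.
\end{proof}

\subsection{Symmetric Powers}

\begin{tm}
\label{hyperbolic}
Let $X$ be a very general complete intersection surface with $K_X=\oh_X(r)$
and $r\geq1$.

(i) $\Sym^kX$ is algebraically hyperbolic for $k\leq r$.

(ii) If $X$ is a surface of degree $d\geq8$ in $\proj^3$, then $\Sym^kX$ is
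algebraically hyperbolic if and only if $k\leq d-3$.
\end{tm}

\begin{proof}
By Section \ref{dictionary}, it is enough to bound $\deg f$ by a constant
times $2g(B)-2$ for $k$-sheeted curves over $B$, with $k$ in the stated
range.

(i) At a good point $b$ the vectors $z^m$, for $z\in Z_b$, are independent.
So $\lambda(b)\neq0$, and \eqref{lambda} is a decomposition of $\lambda(b)$.
The coordinates of $\lambda$ are holomorphic $1$-forms on $B$. They define a
map $[\lambda]:B\to\proj(\TT)$ of degree at most $2g(B)-2$.

Let $\Theta$ be as in Corollary \ref{recover}. It depends only on $X$ and
$k$. The set of $q\in C$ with $([\lambda](\pi(q)),f(q))\in\Theta$ is
constructible and meets every good fiber. As $C$ is irreducible, it contains
the general point. Lemma \ref{compare}(ii) now gives
$$\deg f\leq c\,k\,(2g(B)-2).$$

(ii) For $k\geq d-2$ there are rational curves in $\Sym^kX$, coming from
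tangent plane sections. By (i), it only remains to treat $k$-sheeted curves
with $k=d-3=r+1$, where $r\geq4$.

Suppose that the general set $Z_b$ is not collinear. Then no $r$ of its
points are collinear, since otherwise the remaining point would be uniquely
determined and would define a section of $\pi$. The vectors $z^m$ are
independent by Theorem \ref{points}(i). So \eqref{lambda} is again a
decomposition of a nonzero tensor, and the proof of (i) applies.

Suppose that $Z_b$ lies on a line $\ell_b$. The cycles $\ell_b\cap X-Z_b$
define a map $\theta:B\to\Sym^3X$. Consider the pairs
$(\delta,x)\in\Sym^3X\times X$ such that $\delta+x$ is contained in
$\ell\cap X$ for some line $\ell$. They form a constructible set, which has
finite fibers over $\Sym^3X$ by \eqref{three}. Lemma \ref{compare}(ii) bounds
$\deg f$ by a constant times $\deg\theta$. In particular $\theta$ is
nonconstant. Since $3\leq r$, part (i) bounds $\deg\theta$ by a constant
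times $2g(B)-2$.
\end{proof}

\end{document}
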